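\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\newcommand{\cS}{\mathcal S}
\newcommand{\cA}{\mathcal A}
\newcommand{\E}{\mathbb E}
\renewcommand{\P}{\mathbb P}
\newcommand{\Ent}{\mathbb H}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\Stab}{Stab}
\DeclareMathOperator{\cl}{cl}

\title{Permutations Contained in Approximate Subgroups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We classify the approximate subgroups of $\cS_n$ up to factors of size $n!^{o(1)}$. Every set of small doubling is commensurable with a product of symmetric groups, each acting diagonally on one or more orbits. We deduce a product theorem: if $n!^\gamma\le|A|\le n!^{1-\gamma}$ and $A$ mixes pairs of points, then $|A^3|\ge|A|^{1+\delta}$. We also extend Dixon's theorem to approximate groups: two random permutations lie in no approximate subgroup whose size is in this range. The classification of finite simple groups is not used.
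\end{abstract}

\tableofcontents

\section{Introduction}

Eberhard, Ford and Koukoulopoulos \cite{EFK}, sharpening a theorem of {\L}uczak and Pyber \cite{LP}, estimated how rarely a permutation lies in a transitive group other than $\cS_n$ or $\cA_n$. Results of this kind, like Dixon's theorem \cite{Dix} on random generation, rest on our knowledge of the large subgroups of $\cS_n$. When one asks how \emph{quickly} a set generates, the obstructions are approximate subgroups, and there has been no comparable description of those. This paper gives one for all sets whose size is at least a fixed power of $n!$.

We write $A^k$ for the set of products of $k$ elements of $A$. Call a subgroup of $\cS_n$ \emph{standard} if it has the form $\Sym(T_1)\times\dots\times\Sym(T_s)$, acting through first coordinates after some identification
\[
\{1,\dots,n\}=\bigsqcup_{j=1}^s T_j\times\{1,\dots,k_j\}.
\]
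When every $k_j=1$, this is the \emph{Young subgroup} with parts $T_j$.

\begin{theorem}\label{structure}
For every $\eps>0$ there is a constant $C$ with the following property. Let $A\subset\cS_n$ be nonempty with $|A^2|\le K|A|$, and put $M=CK^Cn!^{\eps}$. Then there is a standard subgroup $H$ with $|H|\le M|A|$ such that $A$ is covered by at most $M$ left cosets of $H$.
\end{theorem}

The point is that $K$ may be a small power of $|\cS_n|$, which is the range needed in the method of Bourgain and Gamburd \cite{BG}. The general structure theorem of Breuillard, Green and Tao \cite{BGT2} concerns bounded $K$. Polynomial ranges of $K$ are understood in simple groups of Lie type of bounded rank, by work of Helfgott \cite{H1}, Breuillard, Green and Tao \cite{BGT1}, and Pyber and Szab\'o \cite{PS}. There, a generating set $A$ satisfies $|A^3|\ge|A|^{1+\delta}$ unless $A^3$ is the whole group. That statement is false for symmetric and alternating groups \cite{PS,Sp}.

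Two earlier results are closest to ours. Helfgott \cite{H2}, building on his work with Seress \cite{HS}, proved a substitute product theorem in which one passes to a power $A^{n^{O(1)}}$ and the gain in the exponent tends to zero with $n$. Keevash and Lifshitz \cite{KL} proved Freiman and Bogolyubov theorems for sets of density at least $\exp(-n^c)$ with $c<1$. Such sets have size $n!^{1-o(1)}$, so their range and ours are complementary.

Theorem~\ref{structure} shows why the naive product theorem fails. Identify the points with $\mathbb Z/n\mathbb Z$, and let $A$ consist of all products of a rotation, a permutation displacing each point by at most $\sqrt n$, and a permutation moving at most $(\log n)^2$ points. Then $|A|$ and $|A^3|$ are both $n!^{1/2+o(1)}$, although $A$ is transitive and generates $\cS_n$. The subgroup $H$ is the Young subgroup whose parts are intervals of length about $\sqrt n$. Such examples disappear once $A$ mixes pairs. Say that $A$ is \emph{$2$-mixing} if it supports a random element $g$ with
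\[
\frac1{2n^2}\le\P(gx=x',\ gy=y')\le\frac2{n^2}\qquad(x\ne y,\ x'\ne y').
\]
For instance, any set containing a $2$-transitive group is $2$-mixing.

\begin{theorem}\label{product}
For every $\gamma>0$ there is $\delta>0$ such that, for large $n$, every $2$-mixing set $A\subset\cS_n$ with $n!^\gamma\le|A|\le n!^{1-\gamma}$ satisfies $|A^3|\ge|A|^{1+\delta}$.
\end{theorem}

Almost every permutation has $O(\log n)$ cycles, and so lies in a conjugate of the example above. The {\L}uczak--Pyber theorem therefore has no direct analogue for approximate groups. Dixon's theorem does have one.

\begin{theorem}\label{dixon}
For every $\gamma>0$ there is $\delta>0$ such that all but a proportion $o(1)$ of pairs $a,b\in\cS_n$ have the following property. Every set $A$ containing $a$ and $b$ with $n!^\gamma\le|A|\le n!^{1-\gamma}$ satisfies $|A^3|\ge|A|^{1+\delta}$.
\end{theorem}

We also obtain the flattening step of the Bourgain--Gamburd method.

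\begin{corollary}\label{flat}
For every $\gamma>0$ there is an integer $k$ such that the following holds for large $n$. Let $\mu$ be a symmetric probability measure on $\cS_n$. Suppose that $\mu(gH)\le n!^{-\gamma}$ for all $g$ and all standard $H$ with $|H|\le n!^{1-\gamma}$. Then $\|\mu^{*k}\|_\infty\le n!^{-1+2\gamma}$.
\end{corollary}

Theorem~\ref{structure} comes from the following statement, which also covers direct powers of symmetric groups.

\begin{theorem}\label{main}
For every $\eps>0$ there are $\delta>0$ and $m_0$ with the following property. Let $m_0\le m\le n$, and let $A\subset\cS_n$ be a nonempty set generating a group whose orbits have size at most $m$. If $|A^2|\le m^{\delta n}|A|$, then $A$ is covered by at most $m^{\eps n}$ left cosets of a standard subgroup of order at most $m^{\eps n}|A|$.
\end{theorem}

To deduce Theorem~\ref{structure}, apply this with $m=n$ and $\eps/2$, and use $n!\ge n^{n/2}$. If $n<m_0$ or $K>n^{\delta n}$, take $H=1$.

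Our arguments use compactness and give no explicit constants. Theorem~\ref{structure} says nothing about sets of size $n!^{o(1)}$, so it does not by itself bound diameters or spectral gaps. We do not know whether the factor $n!^\eps$ can be replaced by $C^n$.

\section{Outline of the proof}\label{outline}

We argue by contradiction with a sequence of counterexamples, using coarse dimensions in the manner of Hrushovski \cite{Hr}. Thus $n\ge m\to\infty$ along a sequence, and sets, subgroups and permutations are sequences of such objects, with the index suppressed. Limits and $o(\cdot)$ are taken along a fixed nonprincipal ultrafilter. Put $\Omega=\{1,\dots,n\}$ and $\ell=\log m$, and define
\[
\lambda(B)=\lim\frac{|B|}{n}\quad(B\subset\Omega),\qquad
\dim E=\lim\frac{\log|E|}{n\ell}.
\]
A quantity is \emph{negligible} if it is $e^{o(n\ell)}$. Note that $e^{O(n)}$ is negligible.

We use two standard facts. First, suppose that for each $j$ some object satisfies the first $j$ of a list of inequalities. Then a single object satisfies them all; we call this \emph{diagonalization}. Second, $\lambda$ extends to the Loeb probability measure on the ultraproduct of the sets $\Omega$ \cite{Lo}. Up to null sets, every measurable set comes from a sequence of sets, and every measurable function with values in $[0,1]$ is the limit of a sequence of functions $\Omega\to[0,1]$.

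An \emph{approximate group} is a set $A=A^{-1}$ containing $1$ such that $A^2$ is covered by a negligible number of left translates of $A$. We always assume that the orbits of $\langle A\rangle$ have size at most $m$. We need two results of Tao \cite[Sections 3 and 4]{T1}.
\begin{itemize}
\item[(T1)] If $|E^2|/|E|$ is negligible, then $E$ is covered by a negligible number of left translates of an approximate group $A\subset\langle E\rangle$ with $\dim A=\dim E$.
\item[(T2)] If $|E^3|/|E|$ is negligible, then $E$ is contained in an approximate group of the same dimension.
\end{itemize}

From now on $A$ is an approximate group. Call a subgroup $L$ \emph{thick} (for $A$) if $\dim(A^2\cap L)=\dim A$.

\begin{lemma}\label{basic}
Let $L$ be a subgroup and let $k\ge2$ be fixed.
\begin{itemize}
\item[(a)] The set $A^k\cap L$ is an approximate group, and its dimension does not depend on $k$.
\item[(b)] If $E\subset A^k$ and $\dim E=\dim A$, then the set of left cosets of $L$ meeting $E$ has dimension $\dim A-\dim(A^2\cap L)$.
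\item[(c)] Subgroups of negligible index are thick. Thick subgroups are closed under finite intersections and under conjugation by elements of $A^k$.
\end{itemize}
\end{lemma}

\begin{proof}
(a) Any fixed power of $A$ is covered by a negligible number of sets $xA$. If $g\in xA\cap L$, then $xA\cap L\subset g(A^2\cap L)$. Both assertions follow.

(b) If $N$ is the number of cosets, then $|E|\le N|A^{2k}\cap L|$ and $N|A^2\cap L|\le|A^{k+2}|$.

(c) By (b), $L$ is thick exactly when $A$ meets a negligible number of its cosets. This gives the first two claims. The last follows from (a) and $g(A^2\cap L)g^{-1}\subset A^{2k+2}\cap gLg^{-1}$.
\end{proof}

For a set $E$ of permutations, let $E|_B$ be the set of their restrictions to $B$, and let $E_{(B)}$ consist of those that fix $B$ pointwise. We write $A^k_{(B)}$ for $(A^k)_{(B)}$, and $\Stab$ for setwise stabilizers. Define
\[
r(B)=\dim A|_B=\dim A-\dim A^2_{(B)},\qquad r(C\mid B)=r(B\cup C)-r(B).
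\]
Lemma~\ref{basic}, applied to the approximate group $A^k_{(B)}$, shows that
\begin{equation}\label{relative}
r(C\mid B)=\dim E|_C\quad\text{whenever }E\subset A^k_{(B)}\text{ and }\dim E=\dim A^2_{(B)}.
\end{equation}
Hence $r(C\mid B)$ is increasing and subadditive in $C$, decreasing in $B$, and at most $\lambda(C)$. Conjugating stabilizers shows that $r(gB)=r(B)$ for $g\in A^k$.

The least measure that dominates $r(\cdot\mid B)$ is
\[
\nu_B(C)=\sup\sum_i r(C_i\mid B),
\]
where the supremum is over finite partitions of $C$. It is finitely additive by subadditivity, and $\nu_B\le\lambda$. It therefore has a density $\alpha_B$ with respect to $\lambda$, taking values in $[0,1]$. We omit the subscript when $B=\emptyset$. One should think of $m^{\alpha(y)}$ as the size of the orbit of $y$.

For a Young subgroup $L$ with parts of size at most $m$, let $c_L(y)$ be the limit of $\ell^{-1}\log|T|$, where $T$ is the part containing $y$. If $L$ is thick, then $r(C)=\dim(A^2\cap L)|_C\le\int_Cc_L\,d\lambda$. Together with Stirling's formula this gives
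\begin{equation}\label{young}
\dim L=\int c_L\,d\lambda,\qquad\text{and}\qquad \alpha\le c_L\ \text{a.e. if $L$ is thick}.
\end{equation}
Our first proposition says that this bound is attained.

\begin{proposition}\label{cells}
There is a thick Young subgroup $L$, with parts of size at most $m$, such that $\dim L\le\nu(\Omega)$.
\end{proposition}

We always have $\dim A\le\nu(\Omega)$. The inequality is strict for a large symmetric group acting diagonally on two orbits, and the second proposition says that diagonal actions are the only cause of this. A \emph{link} is the graph $\Phi\subset\Omega^2$ of a bijection between two disjoint sets, such that $\Stab(\Phi)$ is thick, the domain of $\Phi$ has positive measure, and $\alpha>0$ almost everywhere on this domain.

\begin{proposition}\label{links}
If $\dim A<\nu(\Omega)$, then there is a link.
\end{proposition}

The main step is in Section~\ref{local}, where commutators show that a point whose image is determined by the images of $B\cup B'$ is already determined by $B$ or by $B'$. Proposition~\ref{cells} is proved with entropy in Section~\ref{partitions}, and Proposition~\ref{links} with Fourier analysis in Section~\ref{matchings}. Granting them, we can prove the main theorem.

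\begin{proof}[Proof of Theorem~\ref{main}]
If the theorem fails for some $\eps$, there is a sequence of counterexamples with $\delta\to0$ and $m\to\infty$. By (T1) and Lemma~\ref{basic}(b), it suffices to show that every approximate group $A$ has a thick standard subgroup $L$ with $\dim L\le\dim A$.

Consider the thick standard subgroups with orbits of size at most $m$. The Young subgroup of the orbits of $\langle A\rangle$ is one. By diagonalization there is one, say $L=\prod\Sym(T_j)$, of least dimension.

We first reduce to the case of a Young subgroup. Let $L'$ be the Young subgroup whose parts are the sets $T_j\times\{1\}$ and the remaining singletons. Let $\iota:L'\to L$ be the natural isomorphism, and put $A'=\iota^{-1}(A^2\cap L)$. This is an approximate group with $\dim A'=\dim A$. Suppose $H\le L'$ is standard and thick for $A'$. Then $\iota(H)$ is standard, since each of its orbits is a copy of an orbit of $H$. It is thick for $A$ by Lemma~\ref{basic}(a). We may therefore replace $(A,L)$ by $(A',L')$. Now $A\subset L$, the group $L$ is a Young subgroup, and no thick standard subgroup of $L$ has smaller dimension.

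Intersecting $L$ with the group in Proposition~\ref{cells}, we get $\dim L\le\nu(\Omega)$.

Suppose there is a link, given by $\varphi:D\to D'$. For parts $P,Q$ of $L$, put $D_{P,Q}=\{y\in D\cap P:\varphi y\in Q\}$. The stabilizer of the link in $L$ is the product of the groups $\Sym(D_{P,Q})$, acting diagonally on $D_{P,Q}$ and $\varphi D_{P,Q}$, and the groups $\Sym(P\setminus(D\cup D'))$. It is standard and thick. It acts faithfully on $\Omega\setminus D$, so by \eqref{young} its dimension is at most
\[
\int_{\Omega\setminus D}c_L\,d\lambda\le\dim L-\int_D\alpha\,d\lambda<\dim L.
\]
This is impossible. Proposition~\ref{links} now gives $\dim A=\nu(\Omega)\ge\dim L$.
\end{proof}

\section{A local-to-global principle}\label{local}

Define the \emph{closure} of $B$ to be $\cl(B)=\{\alpha_B=0\}$. It is defined up to a null set, and identities between closures are understood in that sense. We have $B\subset\cl(B)$, $r(\cl(B)\mid B)=0$, and $\cl(gB)=g\cl(B)$ for $g\in A^k$. Closure is monotone in $B$.

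A permutation commuting with many others is determined by its values at a few points. The next lemma is a version of this fact in which the commutators are not trivial, but have few possible values. Put $\eps_j=j^{-1/2}+e^{-\sqrt j}$.

\begin{lemma}\label{commutator}
Let $B,B',C\subset\Omega$ with $\lambda(C\cap\cl(B))=0$. For every fixed $j$ there are disjoint sets $C_1,\dots,C_j\subset C$ such that
\[
r(C\mid B')\le\eps_j+\sum_{i=1}^jr(C_i\mid B\cup B').
\]
\end{lemma}

\begin{proof}
Put $M=A^2_{(B)}\cap\Stab(B')$ and $N=A^2_{(B')}\cap\Stab(B)$. Setwise stabilizers have index at most $2^n$, so $\dim M=\dim A^2_{(B)}$ and $\dim N=\dim A^2_{(B')}$ by Lemma~\ref{basic}.

We first choose $x_1,\dots,x_j\in M$ such that $x_1y,\dots,x_jy$ are distinct for almost every $y\in C$. Suppose $x_1,\dots,x_{i-1}$ have been chosen. For $x\in M$ and $y\in C$, record the least $h<i$ with $xy=x_hy$, if there is one. There are at most $i^n$ possible records, so a subset $M'\subset M$ of full dimension shares one. Let $C'$ be the set of points at which it records an index. All elements of $M'$ agree on $C'$, so $r(C'\mid B)=0$ by \eqref{relative}. Hence $\nu_B(C')=0$. Since $\alpha_B>0$ on $C$, we get $\lambda(C')=0$, and any $x_i\in M'$ will do.

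For $D\subset\Omega$, let $C_0$ be the set of $y\in C$ such that no $x_iy$ lies in $D$. By choosing $D$ at random with density $j^{-1/2}$, we can arrange that $\lambda(D)+\lambda(C_0)\le\eps_j$. Partition $C\setminus C_0$ into sets $C_i$ with $x_iC_i\subset D$.

We now count the restrictions $z|_C$ with $z\in N$. There are at most $m^{|D|+|C_0|}$ choices for $z|_{D\cup C_0}$. Fix one, and write
\[
z=w_iu_i,\qquad u_i=x_i^{-1}zx_i\in A^6,\qquad w_i=zx_i^{-1}z^{-1}x_i\in A^8.
\]
The restriction $u_i|_{C_i}$ is determined by $z|_D$. So $z|_{C_i}$ is determined by the restriction of $w_i$ to the known set $u_iC_i$.

Both $z$ and $x_i$ preserve $B$ and $B'$, and on each of these sets one of them is the identity. Thus $w_i\in A^8_{(B\cup B')}$. Since $u_i$ preserves $B\cup B'$, conjugation by $u_i$ shows that $w_i|_{u_iC_i}$ has at most $\bigl|A^{20}_{(B\cup B')}|_{C_i}\bigr|$ possible values. Multiply these counts and apply \eqref{relative}.
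\end{proof}

\begin{proposition}\label{closure}
For all $B,B'$ we have $\alpha_{B\cup B'}=\alpha_{B'}$ almost everywhere outside $\cl(B)$. In particular $\alpha_B=\alpha$ outside $\cl(B)$, and
\begin{equation}\label{union}
\cl(B\cup B')=\cl(B)\cup\cl(B').
\end{equation}
\end{proposition}

\begin{proof}
Letting $j\to\infty$ in Lemma~\ref{commutator} gives $r(C\mid B')\le\nu_{B\cup B'}(C)$ for every $C$ outside $\cl(B)$. Summing over partitions gives $\nu_{B'}(C)\le\nu_{B\cup B'}(C)$, and the reverse inequality always holds. On $\cl(B)$ we have $\alpha_{B\cup B'}\le\alpha_B=0$. This proves \eqref{union}.
\end{proof}

Later we will average over random sets $B$, so we need estimates that are uniform in $B$.

\begin{lemma}\label{uniform}
For every $\eta>0$ there is $\theta>0$ with the following properties.
\begin{itemize}
\item[(a)] If $r(U\mid B)\le\theta$, then $\lambda(U\setminus\cl(B))\le\eta/2$.
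\item[(b)] If $\lambda(B)\le\theta$, then $\lambda(\cl(B)\setminus\cl(\emptyset))\le\eta$.
\item[(c)] For each term of the sequence and each $B\subset\Omega$, let $\cl^*(B)$ be a largest set $U$ with $\bigl|A^2_{(B)}|_U\bigr|\le m^{\theta n}$. Then $\lambda(\cl^*(B)\triangle\cl(B))\le\eta$ for every $B$.
\end{itemize}
\end{lemma}

\begin{proof}
(a) Put $C=U\setminus\cl(B)$. Lemma~\ref{commutator} with $B'=\emptyset$ gives $r(C)\le\eps_j+j\theta$. Given $\xi>0$, fix a partition $P_1,\dots,P_R$ of $\Omega$ with $\sum r(P_i)\ge\nu(\Omega)-\xi$. Then
\[
\nu(\Omega)-\xi\le\sum_i r(P_i\cap C)+\sum_i r(P_i\setminus C)\le R\,r(C)+\nu(\Omega\setminus C).
\]
So $\nu(C)\le\xi+R(\eps_j+j\theta)$. Choosing $\xi$, $j$ and $\theta$ in turn makes this as small as we please, independently of $B$ and $U$. As $C\subset\{\alpha>0\}$, the same is true of $\lambda(C)$.

(b) We have $r(\cl(B))\le r(B)\le\theta$, so (a) applies with $\emptyset$ in place of $B$.

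(c) By (a), $\lambda(\cl^*(B)\setminus\cl(B))\le\eta/2$. Also $r(\cl(B)\mid B)=0$, so maximality gives $\lambda(\cl^*(B))\ge\lambda(\cl(B))$.
\end{proof}

We can now pass from the local quantity $\alpha$ to the size of $A$.

\begin{lemma}\label{localglobal}
If $\cl(B)=B\cup\cl(\emptyset)$ for every $B$, then $\dim A=\nu(\Omega)$.
\end{lemma}

\begin{proof}
By Proposition~\ref{closure}, the hypothesis gives $\alpha_B=\alpha$ outside $B$. Fix $\eta\in(0,1)$. Among the sets with $r(B)\ge(1-\eta)\nu(B)$, choose one maximizing $\nu(B)$. The maximum is attained by diagonalization, because $\alpha$ is the limit of a sequence of functions.

Suppose $\nu(\Omega\setminus B)>0$. Since $\nu_B(\Omega\setminus B)=\nu(\Omega\setminus B)$, some partition of $\Omega\setminus B$ has a part $C$ with $r(C\mid B)>(1-\eta)\nu(C)$. Then $\nu(C)\ge r(C\mid B)>0$, and $B\cup C$ contradicts the choice of $B$. Hence $\dim A\ge r(B)\ge(1-\eta)\nu(\Omega)$.
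\end{proof}

\section{Invariant partitions}\label{partitions}

In this section we prove Proposition~\ref{cells}. We write $\Ent$ for Shannon entropy, and for a random permutation $X$ we put
\[
h(X)=\frac1n\sum_{y\in\Omega}\Ent(Xy).
\]
The first step is a form of the pinning argument used in statistical physics and in correlation rounding \cite{RT}.

\begin{lemma}\label{pin}
There are $A_1,A_2\subset A$ of the same dimension as $A$ such that independent uniform elements $X\in A_1$ and $X'\in A_2$ satisfy
\[
h(X')=(\nu(\Omega)+o(1))\ell,\qquad h(X'X)=(\nu(\Omega)+o(1))\ell.
\]
\end{lemma}

\begin{proof}
Begin with $X,X'$ independent and uniform on $A$, and put $Y=X'X$. Let $a:\Omega\to[0,1]$ have limit $\alpha$. For fixed $\eta>0$, choose $B$ to maximize
\[
\Ent(Y|_B)-\ell\sum_{y\in B}(a(y)+\eta).
\]
The maximum is nonnegative, while $\Ent(Y|_B)\le(r(B)+o(1))n\ell$ and $r(B)\le\nu(B)$. So $\lambda(B)=0$. Maximality also gives $\Ent(Yy\mid Y|_B)\le(a(y)+\eta)\ell$ for all $y$. By diagonalization we obtain $B$ with $\lambda(B)=0$ and
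\[
\frac1n\sum_y\Ent(Yy\mid Y|_B)\le(\nu(\Omega)+o(1))\ell.
\]

The variable $Z=(X|_B,X'|_{XB})$ determines $Y|_B$, so the same bound holds with $Z$ in place of $Y|_B$. It takes at most $m^{2|B|}$ values, and those of probability below $m^{-2|B|}/n$ have total probability at most $1/n$. We can therefore condition on a value of probability $e^{-o(n\ell)}$ so that $h(X'X)\le(\nu(\Omega)+o(1))\ell$. After this conditioning, $X$ and $X'$ are independent and uniform on sets $A_1,A_2$ of full dimension.

Conditioning on $X$ shows that $h(X'X)\ge h(X')$. Finally, for every $C$,
\[
\sum_{y\in C}\Ent(X'y)\ge\Ent(X'|_C)\ge\log|A_2|-\log|A^2_{(C)}|=(r(C)-o(1))n\ell.
\]
Summing over partitions gives $h(X')\ge(\nu(\Omega)-o(1))\ell$.
\end{proof}

The second step turns this into a partition. It is a version of the strong functional representation lemma of Li and El Gamal \cite{LE}. We prove it by correlated rejection sampling, as in Braverman and Rao \cite{BR}.

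\begin{lemma}\label{sample}
Let $X,X'$ be independent random permutations of a finite set $\Omega$ of size $n$. There is a random function $W:\Omega\to\Omega$, determined by a random variable $T$ independent of $X$, such that
\[
\E\sum_{z\in\Omega}\log|W^{-1}(W(z))|\le n\,h(X'),\qquad
\Ent(W\circ X\mid T)=O\bigl(n(1+h(X'X)-h(X'))\bigr).
\]
\end{lemma}

\begin{proof}
Put $Q(z,w)=\P(X'z=w)$ and $R(y,w)=\P(X'Xy=w)$. Let $T=(w_t,u_t)_{t\ge1}$ be independent uniform samples from $\Omega\times[0,1]$. Let $\tau(z)$ be the first $t$ with $u_t\le Q(z,w_t)$, and put $W(z)=w_{\tau(z)}$. Then $W(z)$ has law $Q(z,\cdot)$.

If $z$ is uniform, then so is $W(z)$, because $Q$ is doubly stochastic. Hence
\[
\Ent(z\mid W(z),T)\le\Ent(z\mid W(z))=\Ent(W(z)\mid z)=h(X').
\]
This is the first assertion.

For the second, fix $y$ and put $z=Xy$ and $w=W(z)$. Let $s\ge0$ be the least integer with $Q(z,w)\le2^sR(y,w)$. Let $N$ count the indices $t\le\tau(z)$ with $u_t\le2^sR(y,w_t)$. The index $\tau(z)$ is one of them, so $(s,N,T)$ determines $w$.

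A sample is accepted for $z$ with probability $1/n$, and satisfies $u_t\le2^sR(y,w_t)$ with probability at most $2^s/n$. Given $z$, the rejected samples are independent of the accepted one. Thus $\E(N\mid z,w)\le1+2^s$. Comparison with the distributions proportional to $2^{-s}$ and $N^{-2}$ now gives
\[
\Ent(w\mid T)\le\Ent(s)+\Ent(N)=O(1+\E s+\E\log N)=O(1+\E s).
\]
Put $I_y=\E\log(Q(z,w)/R(y,w))$. Since $\E\log^+(R/Q)\le\E(R/Q)\le1$, we have $\E s=O(1+I_y)$. Finally $\sum_yI_y=n(h(X'X)-h(X'))$, and we sum over $y$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{cells}]
Apply Lemma~\ref{sample} to the variables of Lemma~\ref{pin}. Since $\ell\to\infty$, we have $\Ent(W\circ X\mid T)=o(n\ell)$. By Markov's inequality, we can fix $T$ so that
\[
\Ent(W\circ X)=o(n\ell),\qquad\sum_z\log|W^{-1}(W(z))|\le(\nu(\Omega)+o(1))n\ell.
\]
Let $L$ be the Young subgroup of the fibres of $W$. The second estimate gives $\dim L\le\nu(\Omega)$. By the first, $W\circ x$ is the same function for all $x$ in a subset $A_3\subset A_1$ of full dimension. Then $A_3A_3^{-1}\subset A^2\cap L$, so $L$ is thick. To bound its parts by $m$, intersect them with the orbits of $\langle A\rangle$.
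\end{proof}

\section{Invariant matchings}\label{matchings}

By \eqref{union}, the condition $y\in\cl(B)$ behaves like a disjunction of conditions $z\in B$. We recover one such $z$ from the first Fourier level. For stronger results on approximate disjunctions, see \cite{FLMM}.

Let $C$ be a finite set and let $0<\beta\le1/2$. Let $B\subset C$ contain each point independently with probability $\beta$, and split $B=B'\sqcup B''$ by independent fair coins. For a function $f$ on subsets of $C$, put
\[
\widehat f(z)=\E f(B)\xi_z,\qquad \xi_z=\frac{1_{z\in B}-\beta}{\sqrt{\beta(1-\beta)}}.
\]

\begin{lemma}\label{fourier}
Let $f$ take values in $\{0,1\}$, and put $p=\E f(B)$. Suppose that $\beta/2\le p\le10^{-6}$, and that $f(B)=\max(f(B'),f(B''))$ fails with probability $e\le\beta/1000$. Then $|\widehat f(z)|\ge\beta/7$ for some $z\in C$.
\end{lemma}

\begin{proof}
Put $q=\E f(B')$ and $\sigma=\sum_z\widehat f(z)^2$. We have $e\le p/500$ and $p\le2q+e$, so $q\ge0.499p$. The correlation $\rho$ between $1_{z\in B}$ and $1_{z\in B'}$ satisfies $\rho^2=(1-\beta)/(2-\beta)\le1/2$.

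Expand $f(B)$ and $f(B')$ in their orthonormal product bases, and apply Cauchy--Schwarz separately to degree one and to the higher degrees. This gives
\[
q-e\le\E f(B)f(B')\le pq+\sqrt{\sigma q/2}+\tfrac12\sqrt{pq}.
\]
Dividing by $q$, we get $\sqrt{\sigma/2q}\ge0.28$, so $\sigma\ge p/20$.

Let $F=\sum_z\widehat f(z)\xi_z$. Since $\E\xi_z^4\le1/\beta$, we have
\[
\E F^4\le3\sigma^2+\beta^{-1}\sigma\max_z\widehat f(z)^2.
\]
Suppose that the maximum is at most $\beta\sigma$. H\"older's inequality then gives $\sigma=\E f(B)F\le p^{3/4}(4\sigma^2)^{1/4}$. So $\sigma\le2p^{3/2}\le p/500$, a contradiction. The maximum therefore exceeds $\beta\sigma\ge\beta^2/40$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{links}]
By Lemma~\ref{localglobal}, there is a set $C$ such that
\[
V=\cl(C)\setminus(C\cup\cl(\emptyset))
\]
has measure $v>0$. Using Lemma~\ref{uniform}(b), choose an integer $J\ge2$ such that, with $\beta=1/J$,
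\begin{equation}\label{beta}
\lambda(B)\le2\beta\quad\Longrightarrow\quad\lambda(\cl(B)\cap V)\le10^{-6}v/8.
\end{equation}
Put $\kappa=\beta/7$. In the same way, choose $\zeta\in(0,v/4]$ such that
\begin{equation}\label{zeta}
\lambda(Z)\le\zeta\quad\Longrightarrow\quad\lambda(\cl(Z)\cap V)\le\kappa^2v/8.
\end{equation}
Finally, let $\eta$ be sufficiently small in terms of $v,\beta,\zeta$, and take $\cl^*$ from Lemma~\ref{uniform}(c).

The operator $\cl^*$ is defined separately for each term of the sequence. Consequently, a bound on the measure of a set built from it, valid for all sequences of arguments, holds uniformly over the arguments up to $o(1)$: apply it to a sequence of worst choices. In particular we may average such bounds.

\medskip\noindent\emph{Large coefficients.}
For $y\in\Omega$ and $B\subset C$, put $f_y(B)=1_{y\in\cl^*(B)}$. Let $B=B'\sqcup B''$ be random as above, and put $p_y=\E f_y(B)$. Also partition $C$ uniformly at random into $B_1,\dots,B_J$, each of which has the law of $B$. Define
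\[
e_y=\P\bigl(f_y(B)\ne\max(f_y(B'),f_y(B''))\bigr)+\P\bigl(f_y(B_1)=\dots=f_y(B_J)=0\bigr).
\]
We have $V\subset\cl(C)$, and $|B|\le2\beta n$ with probability $1-o(1)$. Hence \eqref{union} and \eqref{beta} give
\[
\sum_{y\in V}e_y\le((J+3)\eta+o(1))n,\qquad
\sum_{y\in V}p_y\le(10^{-6}v/8+\eta+o(1))n.
\]
So there is $V_1\subset V$ with $|V_1|\ge vn/2$ on which $e_y\le\beta/1000$ and $p_y\le10^{-6}$. On $V_1$ we also have $Jp_y\ge1-e_y$, so $p_y\ge\beta/2$. By Lemma~\ref{fourier}, every $y\in V_1$ has a neighbour in the bipartite graph
\[
\{(y,z)\in V_1\times C:|\widehat f_y(z)|\ge\kappa\}.
\]

\medskip\noindent\emph{A large matching.}
Let $\Phi$ be a maximal matching in this graph, and let $Z$ be the set of its endpoints in $C$. Suppose that $|\Phi|\le\zeta n$. Then at least $vn/4$ points $y\in V_1$ are unmatched, and each has a neighbour $z\in Z$. The function $f_y(B\setminus Z)$ has coefficient zero at $z$, so Bessel's inequality gives
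\[
\P\bigl(f_y(B)\ne f_y(B\setminus Z)\bigr)\ge\kappa^2.
\]
These probabilities therefore sum to at least $\kappa^2vn/4$. But by \eqref{union} and \eqref{zeta}, their sum over all of $V$ is at most $(\kappa^2v/8+2\eta+o(1))n$. This contradiction shows that $|\Phi|>\zeta n$.

\medskip\noindent\emph{Invariance.}
Put
\[
\Gamma=\{(y,z)\in\Omega\times C:|\widehat f_y(z)|\ge\kappa/2\}.
\]
Bessel's inequality gives $|\Gamma|\le4n/\kappa^2$. Let $g\in A^2\cap\Stab(C)$. Since $\cl(gB)=g\cl(B)$, we have, uniformly in $g$,
\[
\sum_{y\in\Omega}\P\bigl(f_{gy}(gB)\ne f_y(B)\bigr)\le(2\eta+o(1))n.
\]
So the probability is at most $\kappa^2/4$ for all but $\zeta n/2$ points $y$. As $gB$ has the same law as $B$, these points satisfy $|\widehat f_{gy}(gz)-\widehat f_y(z)|\le\kappa/2$ for all $z\in C$. It follows that
\[
\Phi_g=\{(y,z)\in\Phi:(gy,gz)\in\Gamma\}
\]
has at least $\zeta n/2$ elements.

The pair $(\Phi_g,g\Phi_g)$ takes at most $2^{|\Phi|+|\Gamma|}=e^{O(n)}$ values. It therefore takes a single value $(\Phi_0,\Phi_1)$ on a set $E\subset A^2\cap\Stab(C)$ with $\dim E=\dim A$. Then $E^{-1}E\subset A^4\cap\Stab(\Phi_0)$, so $\Stab(\Phi_0)$ is thick. The domain of $\Phi_0$ has positive measure and lies in $V$. Its range lies in $C$, which is disjoint from $V$. Thus $\Phi_0$ is a link.
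\end{proof}

This completes the proofs of Theorems~\ref{main} and~\ref{structure}.

\section{Growth}

From now on $m=n$. Let $\Omega^{(2)}$ be the set of ordered pairs of distinct points. Say that a probability measure $\mu$ \emph{expands on pairs} if its averaging operator on mean-zero functions in $\ell^2(\Omega^{(2)})$ has norm at most $1-\kappa$, for some fixed $\kappa>0$. The same bound then holds on $\Omega$.

\begin{proposition}\label{transitive}
Let $A$ be an approximate group of dimension $\theta>0$ supporting a measure $\mu$ that expands on pairs. Then $\alpha=\theta$ almost everywhere, and there is a thick Young subgroup $L$ with $c_L=\theta$ almost everywhere.
\end{proposition}

\begin{proof}
Each set $U=\{\alpha>t\}$ satisfies $|gU\triangle U|=o(n)$ uniformly for $g\in A$. Expansion forces $\lambda(U)\in\{0,1\}$, so $\alpha$ is constant.

Suppose there is a link $\Phi$, with domain $D$ of size at least $dn$, where $d>0$ is fixed. Let $g_1,\dots,g_j$ lie in a fixed power of $A$, and consider the graph on $\Omega$ with edge set $\bigcup_i g_i\Phi$. The subgroup stabilizing every $g_i\Phi$ is thick. Its elements are determined by their values at one point of each component. So the graph has at least $(\theta-o(1))n$ components, and at least $\theta n/3$ of them have size at most $2/\theta$.

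Let $U$ be the union of these small components. Let $\Psi\subset\Omega^{(2)}$ consist of the pairs lying in a common small component, so that $|\Psi|\le2n/\theta$. If $g$ has law $\mu^{*k}$, then
\[
\E|gD\cap U|\ge\bigl(d\theta/3-(1-\kappa)^k\bigr)n,\qquad
\E|g\Phi\cap\Psi|\le O(1)+(1-\kappa)^kn\sqrt{2/\theta}.
\]
For a large fixed $k$, there is thus $g\in A^k$ such that at least $d\theta n/4$ edges of $g\Phi$ start in a small component and leave it. Adding $g\Phi$ to the graph reduces the number of components by at least $d\theta^2n/16$. This can be repeated any fixed number of times, which is absurd.

So there is no link, and Proposition~\ref{links} gives $\alpha=\nu(\Omega)=\theta$. Proposition~\ref{cells} and \eqref{young} provide $L$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{product}]
If the theorem fails, then (T2) gives a $2$-mixing approximate group of dimension $\theta\in[\gamma,1-\gamma]$. Let $g$ be the random element in the definition of $2$-mixing. The lower bound in that definition shows that its law expands on pairs, with $\kappa=1/4$. Take $L$ from Proposition~\ref{transitive}, and let $T(y)$ be the part containing $y$. There is a set $U$ of measure $1$ on which $|T(y)|\le n^{\theta+o(1)}$ uniformly.

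The part of $L\cap g^{-1}Lg$ containing $y$ is $T(y)\cap g^{-1}T(gy)$. For $y\in U$, the upper bound in the definition gives
\[
\E\,1_{gy\in U}\bigl(|T(y)\cap g^{-1}T(gy)|-1\bigr)\le n^{2\theta-1+o(1)}.
\]
Hence for some $g\in A$, all but $o(n)$ points lie in parts of size at most $1+n^{2\theta-1+o(1)}$. Then
\[
\dim(L\cap g^{-1}Lg)\le\max(2\theta-1,0)<\theta.
\]
But this subgroup is thick by Lemma~\ref{basic}(c), a contradiction.
\end{proof}

\begin{remark}
One cannot conclude that a bounded power of a large $2$-mixing set contains $\cA_n$. Let $n$ be prime, let $D$ be a random set of small fixed density, and put $A=\Sym(\Omega\setminus D)\cup\mathrm{AGL}_1(n)$. For fixed $k$, concentration and a union bound show that any $k+1$ affine maps send linearly many points simultaneously into $D$. So every element of $A^k$ agrees with an affine map on linearly many points, whereas most permutations do not.
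\end{remark}

\begin{proof}[Proof of Theorem~\ref{dixon}]
Put $\eta=\gamma/20$. Say that $g$ \emph{almost normalizes} a Young subgroup $L$ if $L\cap gLg^{-1}$ has at most $\eta n$ parts and has index at most $n^{\eta n}$ in $L$. Call $(a,b)$ \emph{good} if
\begin{itemize}
\item[(i)] the uniform measure on the list $1,a,a^{-1},b,b^{-1}$ expands on pairs, and
\item[(ii)] no Young subgroup of order at most $n^{(1-\gamma/2)n}$ is almost normalized by both $a$ and $b$.
\end{itemize}
Friedman, Joux, Roichman, Stern and Tillich \cite{FJRST} proved that (i) holds with probability $1-o(1)$, for an absolute $\kappa>0$.

For (ii), recall that the double coset $LgL$ is determined by the table $(|P\cap gQ|)_{P,Q}$, indexed by the parts of $L$. It has size $|L|\,[L:L\cap gLg^{-1}]$. There are at most $n^{2\eta n}e^{O(n)}$ tables with at most $\eta n$ nonzero entries. So at most $|L|n^{3\eta n}e^{O(n)}$ permutations almost normalize $L$.

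Young subgroups fall into at most $2^n$ conjugacy classes, and $L$ has at most $n!/|L|$ conjugates. The probability that (ii) fails is therefore at most
\[
2^n\max_L\frac{n!}{|L|}\left(\frac{|L|n^{3\eta n}e^{O(n)}}{n!}\right)^2\le n^{(6\eta-\gamma/2)n}e^{O(n)}=o(1).
\]

It remains to show that good pairs have the stated property for some $\delta>0$ and all large $n$. If not, (T2) gives an approximate group of dimension $\theta\in[\gamma,1-\gamma]$ containing a good pair $(a,b)$. Take $L$ from Proposition~\ref{transitive}, so that $\dim L=\theta$.

For $g\in\{a,b\}$, the group $L\cap gLg^{-1}$ is thick. Its index in $L$ is therefore negligible. By \eqref{young}, almost every point lies in a part of size at least $n^{\theta-o(1)}$, so it has $o(n)$ parts. Thus $a$ and $b$ almost normalize $L$, contrary to (ii).
\end{proof}

\begin{proof}[Proof of Corollary~\ref{flat}]
We use the weighted Balog--Szemer\'edi--Gowers lemma \cite[Section 1.4]{T2}, with norms taken for counting measure. Let $\mu'$ be a symmetric probability measure with $\|\mu'*\mu'\|_2\ge K^{-1}\|\mu'\|_2$, where $K\ge2$. The lemma gives a set $A$ and an element $x$ with
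\[
|A^2|\le K^{O(1)}|A|,\qquad|A|\le K^{O(1)}\|\mu'\|_2^{-2},\qquad\mu'(xA)\ge K^{-O(1)}.
\]

Take $K=n!^\delta$ with $\delta$ small in terms of $\gamma$. Let $\mu'$ be a convolution power of $\mu$, so that it inherits the hypothesis on cosets, and suppose that $\|\mu'\|_2^2\ge n!^{-1+2\gamma}$. If the lemma applied, then Theorem~\ref{structure} with $\eps=\gamma/2$ would give a standard subgroup of order at most $n!^{1-\gamma}$ with a coset of $\mu'$-measure greater than $n!^{-\gamma}$. Hence $\|\mu'*\mu'\|_2<n!^{-\delta}\|\mu'\|_2$.

After at most $\lceil1/\delta\rceil$ squarings we therefore have $\|\mu'\|_2^2<n!^{-1+2\gamma}$. The result follows from $\|\mu'*\mu'\|_\infty\le\|\mu'\|_2^2$.
\end{proof}

\end{document}
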